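\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}\newcommand{\F}{\mathbb F}
\newcommand{\cA}{\mathcal A}\newcommand{\cC}{\mathcal C}\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}\newcommand{\cL}{\mathcal L}\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\DeclareMathOperator{\gr}{gr}\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}\DeclareMathOperator{\re}{Re}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
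\newtheorem{remark}[theorem]{Remark}

\title[Hodge norms and weight-monodromy]{Hodge norms on dual graphs and the weight-monodromy conjecture for families over curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Deligne's weight-monodromy conjecture for the cohomology of an arbitrary curve over a $p$-adic field, with coefficients in any tensor construction on families of elliptic curves, abelian surfaces and abelian varieties with real multiplication. This gives the conjecture for Kuga--Sato varieties of every dimension over every curve, and for the Galois representations of noncongruence modular forms at bad primes. The proof replaces tilting by a maximum principle on the dual graph of the curve. It applies to general abelian schemes under a hypothesis on monodromy in the special fibre.
\end{abstract}

\maketitle

\section{Introduction}

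\subsection{The weight-monodromy conjecture}

Let $K$ be a finite extension of $\Q_p$ with residue field $\F_q$, and let $\ell\ne p$ be a prime. A $\overline\Q_\ell$-representation $\mathsf M$ of $G_K$ that comes from geometry has two structures. A lift $\Phi$ of geometric Frobenius grades it by weight, and inertia gives a nilpotent operator $N$ that lowers weights by two. We call $\mathsf M$ \emph{pure of weight $n$} if, for all $i\ge0$, the operator $N^i$ is an isomorphism from the part of weight $n+i$ to the part of weight $n-i$.

\begin{conjecture}[Deligne \cite{D1}]\label{conj}
If $X$ is smooth and projective over $K$, then $H^n(X_{\overline K},\overline\Q_\ell)$ is pure of weight $n$.
\end{conjecture}

For a variety over a number field, this implies that the local factors of the $L$-function of $H^n$ have no poles with $\re s>n/2$, even at bad primes.

The analogue in equal characteristic is a theorem \cite{D3,I2}. In mixed characteristic the conjecture is known for abelian varieties, for surfaces \cite{RZ,dJ}, for certain threefolds and $p$-adically uniformized varieties \cite{I1,I3}, and when the logarithmic special fibre lifts to characteristic zero \cite{Nak}. Scholze \cite{PS} proved it for complete intersections in toric varieties, and Wear \cite{W} for complete intersections in abelian varieties. Both replace the variety by an approximation in characteristic $p$.

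We study varieties fibred over a curve. Call an abelian variety \emph{small} if it is geometrically isogenous to a product in which each factor either has dimension at most two or has real multiplication by a field of degree equal to its dimension. The number of factors is arbitrary. Throughout, $C$ is a smooth projective geometrically connected curve over $K$, $j:U\to C$ is a dense open subset, $\cA\to U$ is an abelian scheme, and $H$ is its $\overline\Q_\ell$-Tate module. This is a lisse sheaf of weight $-1$.

\begin{theorem}\label{thm:main}
Let $V$ be a direct summand of $H^{\otimes k}$. Assume one of the following.
\begin{enumerate}
\item The generic fibre of $\cA$ is small.
\item $\cA$ is arbitrary, and $V=\Sym^kW$ for a direct summand $W\subset H$ of rank two.
\end{enumerate}
Then $H^i(C_{\overline K},j_*V)$ is pure of weight $i-k$ for all $i$.
\end{theorem}

There is no condition on $p$, on the curve, or on its reduction. For modular and Shimura curves such statements are due to Carayol \cite{Car} and T.~Saito \cite{TS1,TS2}, whose proofs use the explicit special fibres of those curves. Theirs is the closest earlier work that we know.

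\begin{corollary}\label{cor:var}
Let $f:X\to C$ be a morphism from a smooth projective variety, whose geometric generic fibre is a product of curves of genus at most two and small abelian varieties. Then Conjecture \ref{conj} holds for $X$ in either of these cases:
\begin{enumerate}
\item $\dim X\le4$;
\item each component of each singular fibre has a resolution that satisfies the conjecture.
\end{enumerate}
\end{corollary}

Case (2) includes the Kuga--Sato desingularizations of all fibre powers of all semistable elliptic surfaces, as the components of their singular fibres are toric.

\begin{corollary}\label{cor:scholl}
The Galois representation attached by Scholl \cite{Sch} to cusp forms of weight $r+2$ on any finite index subgroup of $\SL_2(\Z)$ is pure of weight $r+1$ at every finite place not dividing $\ell$.
\end{corollary}

We deduce Theorem \ref{thm:main} from a statement about arbitrary abelian schemes. On each component of the special fibre of a suitable model of $C$, the sheaf $V$ induces a graded local system $\gr V$. A monodromy-invariant tensor is \emph{Lefschetz} if it is built from invariant vectors of $\gr H$ and endomorphisms (Definition \ref{def:lef}).

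\begin{theorem}\label{thm:general}
Let $V$ be a direct summand of $H^{\otimes k}$. Suppose that $(C,U,\cA)$ has a good model (Definition \ref{def:good}) on each of whose components all invariants of $\gr V$ and $\gr V^\vee$ are Lefschetz. Then $H^i(C_{\overline K},j_*V)$ is pure of weight $i-k$ for all $i$.
\end{theorem}

We do not prove Conjecture \ref{conj} in general, and we are not able to remove the hypothesis of Theorem \ref{thm:general}. Remark \ref{rem:end} explains what is missing.

\subsection{Positivity in place of tilting}

All stalks of $V$ are pure, but local purity is not enough. Lu and Zheng \cite{LZ} construct a monodromy-pure perverse sheaf on a curve whose cohomology is not pure. The additional input here is positivity, as in \cite{RZ}. M.~Saito \cite{MS} showed that the standard conjectures would supply enough positivity in general. We need only the positivity of the Rosati involution, the monodromy pairing and the N\'eron--Tate height.

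Here is the argument for $V=\overline\Q_\ell(1)$. Consider a class in $H^1(C_{K^{\rm nr}},V)$ on which Frobenius has weight zero. It has a residue along each component of a semistable special fibre, and these residues form a harmonic function on the dual graph. Such a function is constant, so the class is a multiple of the Kummer class of a uniformizer, and it dies over $\overline K$.

For general $V$, a class that violates the conjecture has residues $x(s)$ in a vector space that varies with the point $s$ of the graph. We give these spaces Hermitian norms and set $g(s)=|x(s)|^2$. The function $g$ is convex along edges. At each vertex, the sum of its outgoing slopes is a N\'eron--Tate height, hence nonnegative. These two facts force $g$ to be constant, and the case of equality shows that the class dies over $\overline K$. This is modelled on the plurisubharmonicity of Hodge norms in the work of Griffiths and Schmid.

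\subsection{Outline}

Section \ref{s:bg} recalls the monodromy of degenerating abelian varieties. Section \ref{s:norms} constructs the norms and checks the hypothesis of Theorem \ref{thm:general} in the situation of Theorem \ref{thm:main}. Sections \ref{s:edge} and \ref{s:vertex} prove the inequalities along edges and at vertices. Section \ref{s:proof} combines them.

\section{Background on degenerating abelian varieties}\label{s:bg}

In this section we choose a model of $C$ and describe $H$ near its special fibre. Fix an isomorphism $\overline\Q_\ell\cong\CC$, a generator of $\Z_\ell(1)$, and a uniformizer $\pi$ of $K$. We write $V_\ell$ for Tate modules with coefficients in $\CC$, and we display Tate twists only when they affect weights. Until the end of the proof of Proposition \ref{prop:key}, we take $V=H^{\otimes k}$ and $w=-k$ unless otherwise stated.

\subsection{Good models}

\begin{definition}\label{def:good}
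A \emph{good model} is a regular projective model $\cC$ of $C$ over $\mathcal O_K$ with the following properties.
\begin{enumerate}
\item The special fibre $\cC_0$ is reduced with strict normal crossings, and its components and nodes are defined over $\F_q$.
\item The points of $C\setminus U$ are rational. Their closures are disjoint sections in the smooth locus, and each component of $\cC_0$ meets one of them.
\item $\cA$ is principally polarized, has constant $\ell^2$-torsion, and extends to a semi-abelian scheme $\cG$ over $\cC$.
\end{enumerate}
A \emph{cusp} is a point where one of these sections meets $\cC_0$. A \emph{special point} is a node or a cusp.
\end{definition}

\begin{lemma}\label{lem:good}
A good model exists after extending $K$, passing to a finite cover of $C$, shrinking $U$, and replacing $\cA$ by an isogenous abelian scheme.
\end{lemma}

\begin{proof}
A finite cover and an isogeny give the polarization and the level structure. Then $C$ maps to a toroidal compactification of the moduli space. This is proper over $\mathcal O_K$ and carries a semi-abelian scheme \cite[IV.6.7]{FC}. After extending $K$, there is a semistable model of the marked curve to which the map extends \cite{Liu}. Blow up the nodes until the model is regular, and add marked points.
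\end{proof}

These changes do not affect our theorems. Purity is insensitive to extending $K$, the sheaf $j_*V$ does not change when $U$ shrinks, and its cohomology is a direct summand of the cohomology on a finite cover.

Fix a good model. The monodromy of $H$ is pro-$\ell$, hence tame along $\cC\setminus U$. From now on $\cC_0$ and its components are taken over $\overline\F_q$.

\subsection{Monodromy at a point}\label{ss:point}

Let $z$ be a special point on a component $E$. Choose parameters $f_1,f_2$ at $z$ with $E=\{f_1=0\}$. At a node we take $f_1f_2=\pi$. At a cusp we take $f_1=\pi$, and $f_2=0$ is the section. Adjoining $\ell$-power roots of $f_1$ and $f_2$ gives a stalk $H_z$ with an action of Frobenius. Let $N$ and $N_2$ be the logarithms of monodromy around $f_1=0$ and $f_2=0$. Any other closed point of $\cC_0$ can be treated as a cusp with $N_2=0$.

Let $T_z$ and $B_z$ be the toric and abelian parts of $\cG_z$. We use the following facts from \cite[Chapter III, \S\S7--10]{FC}.
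\begin{itemize}
\item The weight decomposition is $H_z=H^0\oplus H^{-1}\oplus H^{-2}$, with $H^{-2}=V_\ell T_z$ and $H^{-1}=V_\ell B_z$.
\item The Weil pairing $\psi$ restricts on $H^{-1}$ to that of a polarization of $B_z$, and it puts $H^0$ in duality with $H^{-2}$. So the cocharacters of $T_z$ give real structures on $H^{-2}$ and $H^0$.
\item $N$ and $N_2$ kill $H^{-1}\oplus H^{-2}$ and map $H^0$ to $H^{-2}$. The forms $\psi(y,Ny')$ and $\psi(y,N_2y')$ on $H^0_\R$ are real, symmetric and positive semidefinite, and their sum is positive definite.
\end{itemize}
The last statement fixes our sign convention for all Weil pairings.

Put $N'=N_2-N$ at a node and $N'=N_2$ at a cusp, and set $N(s)=N+sN'$. The \emph{edge} of $z$ is the interval $0<s<1$ at a node and $0<s<\infty$ at a cusp. Viewing a node from its other component replaces $s$ by $1-s$.

Diagonalize the two forms simultaneously. We get real bases $y_i$ of $H^0$ and $t_i$ of $H^{-2}$ with $\psi(y_i,t_j)=\delta_{ij}$, and a partition $I\sqcup I'$ of the indices, such that
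\[
N(s)y_i=\lambda_i(s)t_i,\qquad \lambda_i(s)=1+\beta_is\ \ (i\in I),\qquad\lambda_i(s)=s\ \ (i\in I').
\]
Each $\lambda_i$ is positive on the edge. Let $(L_i,Y_i,R_i)$ be the $\mathfrak{sl}_2$-triple supported on the span of $y_i,t_i$ with
\[
L_iy_i=t_i,\qquad R_it_i=y_i,\qquad Y_iy_i=y_i,\qquad Y_it_i=-t_i .
\]
These act on $V_z$ as derivations. A subscript $I$ or $I'$ denotes the sum over that set, and $L,Y,R$ are the sums over all indices. Thus
\[
N=L_I,\qquad N'=L_{I'}+\sum_{i\in I}\beta_iL_i .
\]
Write $V^{(a)}$ for the eigenspace $Y=a$ in $V_z$. It is the part of Frobenius weight $w+a$. For $v\in V_z$, write $v_a$ for its component in the eigenspace $Y_I=a$.

\subsection{Monodromy along a component}\label{ss:comp}

Let $E^\circ\subset E$ be the complement of the special points, let $\Gamma=\pi_1(E^\circ)$, and let $F=\overline\F_q(E)$. By Abhyankar's lemma, the nearby cycles of $H$ on $E^\circ$ form a lisse sheaf with an endomorphism $N$. We still denote it by $H$. Its stalk at a special point $z$ is $H_z$, and the logarithm of its local monodromy there is $N'$.

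Over $E^\circ$, the scheme $\cG$ is an extension of an abelian scheme $B$ by a torus $T$, which is split because of the level structure. Filter $H$ by
\[
M_{-1}=\operatorname{im}N=V_\ell T,\qquad M_0=\ker N=V_\ell\cG,\qquad M_1=H .
\]
Then $\gr_{\pm1}H$ are constant and $\gr_0H=V_\ell B$. Give $V$ the tensor product filtration. The sheaf $\gr_aV$ is pure of weight $w+a$, and at a special point the filtration is split by the grading $Y_I$.

The extension $\cG$ is classified by a homomorphism $X^*(T)\to B^\vee(F)=B(F)$. By duality, the extension $H/M_{-1}$ of $\gr_1H$ by $V_\ell B$ is, up to sign, the Kummer class of this homomorphism.

Let $G$ be the Zariski closure of the image of $\Gamma$ on $V_\ell B$. It is connected, since $\Gamma$ acts trivially modulo $\ell^2$. It is semisimple by \cite[1.3.9, 3.4.1]{D3}. Connectedness implies that all geometric endomorphisms of $B$ are defined over $F$. By the Lang--N\'eron theorem, $(V_\ell B)^G=V_\ell B_0$, where $B_0$ is the $F/\overline\F_q$-trace of $B$.

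We also use the theorem of Tate, Zarhin and Mori \cite[Chapter XII]{MB}. Over a global function field, $V_\ell B$ is a semisimple Galois module with commutant $\End(B)\otimes\CC$.

\section{Hodge norms}\label{s:norms}

We now put inner products on the stalks $H_z$. We need them to agree at the two ends of an edge, and to agree on invariant tensors at the various special points of a component.

\subsection{Norms on Tate modules}

\begin{lemma}\label{lem:J}
One can choose an antilinear map $J$ on $V_\ell A$ for every abelian variety $A$ over $\overline\F_q$, with the following properties. We have $J^2=-1$, the maps $J$ commute with all homomorphisms, and $\psi(v,Jv')$ is a positive definite Hermitian form for every polarization.
\end{lemma}

\begin{proof}
Choose one polarized $A$ in each simple isogeny class. The Rosati involution $\dagger$ is positive, so the group $\{u\in\End(A)\otimes\R:u^\dagger u=1\}$ is compact and spans $\End(A)\otimes\R$. It lies in a maximal compact subgroup of $\Sp(V_\ell A,\psi)$. Such a subgroup is the centralizer of an antilinear $J$ with $J^2=-1$ and $\psi(v,Jv')$ positive definite. So this $J$ commutes with $\End(A)$.

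By Poincar\'e reducibility, these choices extend uniquely to a functorial $J$. On a product of the chosen varieties, any polarization differs from the product polarization by an element $u^\dagger u$ with $u$ a real automorphism. This gives positivity in general.
\end{proof}

At a special point $z\in E$, extend $J$ from $V_\ell B_z$ to $H_z$ by $Jy_i=t_i$ and $Jt_i=-y_i$. Set $(v,v')=\psi(v,Jv')$, and give $V_z$ the tensor product inner product. The vectors $y_i,t_i$ are orthonormal, each $Y_i$ is self-adjoint, and $L_i^*=R_i$. Using the grading $Y_I$, we also regard $J$ and $(\ ,\ )$ as structures on $\gr H_z$.

For $s$ in the edge, define
\[
D(s)=\prod_i\lambda_i(s)^{Y_i/2},\qquad |v|_s=|D(s)v| .
\]
Then $D(s)N(s)D(s)^{-1}=L$. The norm $|\ |_s$ is given by the form $\psi(y,N(s)y')$ on $H^0$, its dual on $H^{-2}$, and Lemma \ref{lem:J} on $H^{-1}$. It is therefore independent of the basis, and at a node it is the same for both components.

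\subsection{Lefschetz tensors}

The next definition is a variant of Milne's Lefschetz classes \cite{Mi1}. Let $\theta\in V_\ell B\otimes V_\ell B$ be the tensor dual to $\psi$.

\begin{definition}\label{def:lef}
An element of $\gr H^{\otimes k}$ is \emph{Lefschetz} on $E$ if it is a linear combination of permuted tensor products of vectors in $(\gr H)^\Gamma$ and tensors $(u\otimes1)\theta$ with $u\in\End(B)$.
\end{definition}

For a direct summand $V\subset H^{\otimes k}$, we use $\psi$ to regard $V^\vee(k)$ as a direct summand of $H^{\otimes k}$ too.

\begin{proposition}\label{prop:flat}
Let $x\in\gr V$ be Lefschetz on $E$. There is a $\Gamma$-invariant linear form $\bar x$ on $\gr V$ that equals $(\,\cdot\,,x)$ at every special point of $E$.
\end{proposition}

\begin{proof}
Write $J_z$ for $J$ at $z$. As $\psi$ is invariant, it suffices to show that $J_z^{\otimes k}x$ is an invariant tensor that does not depend on $z$. We check this on the generators.

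The map $J_z$ equals $N$ on real vectors of $\gr_1H$, and $-N^{-1}$ on real vectors of $\gr_{-1}H$. The subspace $V_\ell B_0$ has weight $-1$, and it is embedded in $V_\ell B_z$ by a homomorphism $B_0\to B_z$. So $J_z$ restricts to the map $J$ of $B_0$. This handles $(\gr H)^\Gamma$.

The identity $\psi(Jv,Jv')=\overline{\psi(v,v')}$ shows that $J_z\otimes J_z$ fixes $\theta$. It remains to see that $u\in\End(B)$ commutes with $J_z$ on $\gr_0H_z$. The endomorphism $u$ extends to the semi-abelian model $\cG|_E/T$ of $B$ \cite[I.2]{FC}, and it preserves weights. In weight $-1$ it acts by an endomorphism of $B_z$, so it commutes with $J_z$. In weight $-2$ it acts through cocharacters, so it is real. The same holds for $u^\dagger$, so $u$ is also real in weight $0$. Finally $u$ commutes with $N'$, and on $\gr_0H_z$ the map $J_z$ equals $N'$ on real vectors of weight $0$.
\end{proof}

\subsection{Small abelian varieties}

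\begin{proposition}\label{prop:small}
In either case of Theorem \ref{thm:main}, all invariants of $\gr V$ and $\gr V^\vee$ are Lefschetz on every component of a good model.
\end{proposition}

\begin{proof}
In case (2), the image of $G$ on $\gr W$ is trivial or $\SL_2$. If it is trivial, every tensor in $\gr W$ is Lefschetz. If it is $\SL_2$, then $\Sym^k\gr W$ has no invariants for $k>0$. The same applies to $W^\vee$.

In case (1), the abelian variety $B$ is small. Indeed, a factor of $\cA$ with real multiplication has either good or purely toric reduction along $E$. Descend $B$ to a global function field, large enough that the product decomposition is defined and the arithmetic monodromy group $G'$ is connected. Then $G'=GZ$ for a central torus $Z$.

We claim that $V_\ell B$ is the sum of $V_\ell B_0$ and of $G'$-modules $W$ with the following properties: $W$ has dimension two or four, it carries a symplectic form with cyclotomic multiplier, and $G$ maps onto $\Sp(W)$.

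For a factor with real multiplication, the Tate module splits into pieces of rank two. Their Frobenius determinants are totally real Weil numbers, so their determinants are cyclotomic. The claim follows for such a factor, and in particular for elliptic curves.

For an abelian surface, the image of $G$ is a connected semisimple subgroup of $\Sp_4$. The claim follows by taking isotypic components, unless this image is $\SL_2$ acting through $\Sym^3W$ or $W\oplus W$, with $W$ standard. Note that the ratio of the two eigenvalues of Frobenius on $W$ cannot be a root of unity at every closed point. These roots of unity would have bounded order, which contradicts Chebotarev's theorem.

In the case $\Sym^3W$, the Newton slopes at any place above $p$ have the form $\frac12\pm v,\frac12\pm3v$. The slopes of an abelian surface lie in $\{0,\frac12,1\}$, so $v=0$. By Kronecker's theorem the ratio is always a root of unity, so this case does not occur.

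In the case $W\oplus W$, the claim holds if $Z$ acts by scalars. Suppose it does not. Then $Z$ has two isotropic eigenspaces, so the endomorphism algebra is quadratic with nontrivial Rosati involution. It is therefore an imaginary quadratic field. The determinant of Frobenius over this field, divided by the cyclotomic character, is not a root of unity at any closed point. Hence $p$ splits as $\mathfrak p\bar{\mathfrak p}$, and at each closed point the $\mathfrak p$-divisible group has height two and dimension different from one. It is thus \'etale or multiplicative. The two eigenvalues on an eigenspace then have equal valuations at all places, and their ratio is again a root of unity. This contradiction proves the claim.

By Goursat's lemma, $G$ maps onto the product of the groups $\Sp(W)$, one for each $G$-isomorphism class. Two of the $W$ that are isomorphic over $G$ differ by a character of $G'$. Comparing multipliers shows that its square is trivial, so it is trivial. By the theorem of Tate, Zarhin and Mori, every $G$-endomorphism of $\bigoplus W$ lies in $\End(B)\otimes\CC$. The first fundamental theorem for symplectic groups now shows that all invariants are Lefschetz.
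\end{proof}

\section{Convexity along edges}\label{s:edge}

This section is linear algebra at one special point $z\in E$. The cohomology of $V$ on the complement of $f_1f_2=0$ in the strict henselization at $z$ is computed by the Koszul complex of $N$ and $N'$. So a class of weight $w+2$ in degree one is given by a pair
\[
(n,n')\in V^{(0)}\times V^{(0)},\qquad Nn'=N'n,
\]
modulo the coboundaries $(Nv,N'v)$ with $v\in V^{(2)}$. We call this a \emph{local class}. It is \emph{constant} if it has a representative $(\sigma,0)$ with $N\sigma=N'\sigma=0$. A constant class is the cup product of $\sigma$ with the Kummer class $[\pi]$.

\subsection{The norm of a local class}

Put $n(s)=n+sn'$. Let $\Pi$ be the orthogonal projection of $V_z$ onto the invariants of $(L,Y,R)$, and define
\[
g(s)=|\Pi D(s)n(s)|^2 .
\]
This is the square of the quotient norm, for $|\ |_s$, of $n(s)$ in $V^{(0)}/N(s)V^{(2)}$. So $g$ depends only on the class, and at a node the other component gives the function $g(1-s)$. Since $Y_i=[R,L_i]$, we have
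\begin{equation}\label{eq:PYP}
\Pi Y_i\Pi=0 .
\end{equation}

\begin{proposition}\label{prop:convex}
We have $g''\ge0$ on the edge. If $g''$ vanishes at some point, the local class is constant.
\end{proposition}

\begin{proof}
Let $u=D(s)n(s)$ and $a=D(s)n'$. Put $\mu_i=\lambda_i'/\lambda_i$, $Z=\sum\mu_iY_i$ and $L_\mu=\sum\mu_iL_i$. Differentiating, and using $N(s)n'=N'n(s)$, we get
\[
\dot u=\tfrac12Zu+a,\qquad\dot a=\tfrac12Za,\qquad La=L_\mu u .
\]
Fix $s_0$. After subtracting a coboundary, $x=u(s_0)$ is invariant under $(L,Y,R)$. We now work at $s_0$. We have $LZx=2L_\mu x=2La$. So $b=a-\frac12Zx$ lies in $V^{(0)}$ and is killed by $L$, which means that it is invariant. By \eqref{eq:PYP},
\[
\Pi\dot u=b,\qquad
(\ddot u,x)=\bigl(\tfrac12\dot Zx+\tfrac14Z^2x+Za,\ x\bigr)=\tfrac34|Zx|^2 .
\]
Therefore
\[
g''(s_0)=2|b|^2+\tfrac32|Zx|^2\ge0 .
\]
If this vanishes, then $a=0$, so $n'=0$. It follows that $n$ is killed by $N(s_0)$ and by $N'$.
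\end{proof}

\begin{lemma}\label{lem:cusp}
If $z$ is a cusp and $n'\in N'V_z$, then $g$ is non-increasing.
\end{lemma}

\begin{proof}
We may assume $n'=0$, so that $N'n=0$. Let $Y_+$ be the sum of the $Y_i$ for which $\lambda_i$ is nonconstant. Then $N'$ is the lowering operator of an $\mathfrak{sl}_2$-triple with neutral element $Y_+$, so $n$ lies in the sum of the eigenspaces $Y_+\le0$. As $s\to\infty$, the operator $D(s)$ is $s^{Y_+/2}$ times a bounded operator. So $g$ is convex and bounded as $s\to\infty$, hence non-increasing.
\end{proof}

\subsection{The end of an edge}

The norms $|\ |_s$ degenerate at $s=0$ when $B$ has bad reduction at $z$. The next lemma computes the slope of $g$ there. We repeatedly use that $N=L_I$ has $Y_I$-degree $-2$, and that $N'$ is $L_{I'}$ plus a term of $Y_I$-degree $-2$.

\begin{lemma}\label{lem:slope}
Suppose that $n\in M_0$, that $n'\in M_1$, and that $x=n_0$ is killed by $N$. After subtracting the coboundary of an element of $M_1$, we have $n'\in M_0$. The vector $x$ is invariant under both $(L_I,Y_I,R_I)$ and $(L_{I'},Y_{I'},R_{I'})$, and
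\[
g(s)=|x|^2+2s\re(n',x)+O(s^{3/2})\qquad(s\to0).
\]
\end{lemma}

\begin{proof}
The component $n'_1$ has $Y_{I'}=-1$. So it equals $L_{I'}v$ for some $v$ with $Y_I=Y_{I'}=1$. Subtracting the coboundary of $v$ gives $n'\in M_0$ and does not change $x$.

Now $N'n=Nn'\in M_{-2}$, so $L_{I'}$ kills $x$ and $n_{-1}$. Since $Y_Ix=Y_{I'}x=0$, the vector $x$ is invariant under both triples. Since $n_{-1}$ has $Y_{I'}=1$, it is zero.

On $V^{(0)}$, the factor $s^{Y_{I'}/2}$ of $D(s)$ multiplies the component with $Y_I=-a$ by $s^{a/2}$. Hence
\[
D(s)n(s)=x+s\Bigl(n'_0+n_{-2}+\tfrac12\sum_{i\in I}\beta_iY_ix\Bigr)+O(s^{3/2}).
\]
The vector $n_{-2}$ is orthogonal to $x$, and so is each $Y_ix$ by \eqref{eq:PYP}.
\end{proof}

The last lemma of this section is for the case of equality.

\begin{lemma}\label{lem:rigid}
Suppose that $n,n'\in M_0$ and $Nn_0=0$. Suppose also that $(n,n')=(\sigma+Nv,N'v)$, where $N\sigma=0$ and $v\in V^{(2)}$. Then $v\in M_0$. If $n'=0$, then $v=0$.
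\end{lemma}

\begin{proof}
We have $\sigma\in\ker N\subset M_0$, so $Nv\in M_0$. As $N$ is injective where $Y_I>0$, we get $v\in M_2$. Next, $N^2v_2=N(n_0-\sigma_0)=0$, so $v_2=0$. Then $N'v\in M_0$ gives $L_{I'}v_1=0$. As $v_1$ has $Y_{I'}=1$, it vanishes.

If $n'=0$, a nonzero top component $v_a$ of $v$ would be killed by $L_{I'}$. This is impossible, because it has $Y_{I'}=2-a>0$.
\end{proof}

\section{Heights at vertices}\label{s:vertex}

We now fix a component $E$ and add up the slopes at its special points. A residue formula expresses the sum as a cup product, which we identify with a height.

\subsection{A residue formula}

For a lisse sheaf $\cM$ on $E^\circ$, a class in $H^1(E^\circ,\cM)$ is \emph{parabolic} if it vanishes near each special point. With $\iota:E^\circ\to E$ the inclusion, the parabolic classes form $H^1(E,\iota_*\cM)$. Parabolic classes in dual sheaves have a cup product in $H^2(E,\CC)=\CC$. The next two lemmas are familiar from the theory of biextensions and heights (compare \cite{Be}). We include proofs because the sign matters.

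\begin{lemma}\label{lem:res}
Let $0\to\CC\to\cL\to\cM\to0$ be an extension of lisse sheaves on $E^\circ$ whose class $\beta\in H^1(E^\circ,\cM^\vee)$ is parabolic. Let $c\in H^1(E^\circ,\cL)$ have parabolic image $\alpha\in H^1(E^\circ,\cM)$. Near each special point $z$, the class $c$ comes from a unique local class with coefficients in $\CC$. Let $r_z\in\CC$ be its residue. Then $\sum_zr_z=\epsilon\,\alpha\cup\beta$, for a sign $\epsilon$ that depends only on conventions.
\end{lemma}

\begin{proof}
The extension splits near each special point, so it stays exact after applying $\iota_*$ or $R^1\iota_*$. This gives the existence and uniqueness of $r_z$. Apply the triangle $\iota_*\to R\iota_*\to R^1\iota_*[-1]$ to the extension. The classes $\alpha\in H^1(E,\iota_*\cM)$ and $(r_z)\in H^0(E,R^1\iota_*\CC)$ both come from $c$. So their images in $H^2(E,\CC)$ under the two connecting maps agree up to a universal sign. These images are $\pm\alpha\cup\beta$ and $\sum r_z$.
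\end{proof}

Let $\mathsf b$ be an invariant bilinear form on $\cM$, and let $\alpha,\alpha'$ be parabolic classes in $\cM$. We write $\{\alpha,\alpha'\}_{\mathsf b}=\epsilon\,\alpha\cup\beta$, where $\beta$ is the extension on which $\gamma\in\Gamma$ acts by
\[
(a,v)\longmapsto\bigl(a+\mathsf b(\gamma v,\alpha'(\gamma)),\ \gamma v\bigr).
\]
This expression is linear in each of $\alpha$, $\alpha'$ and $\mathsf b$, and it is functorial in $\cM$.

For $P\in B(F)$, let $\kappa(P)\in H^1(E^\circ,V_\ell B)$ be its Kummer class. It is parabolic, because a multiple of $P$ extends to the semi-abelian model and is therefore locally $\ell$-divisible. Let $\langle\ ,\ \rangle$ be the N\'eron--Tate pairing. It is positive definite on $B(F)\otimes\R$, since $B_0(\overline\F_q)$ is torsion.

\begin{lemma}\label{lem:NT}
We have $\{\kappa(P),\kappa(P')\}_\psi=-\langle P,P'\rangle$.
\end{lemma}

\begin{proof}
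Replace $P$ and $P'$ by multiples that extend to the semi-abelian model. The Poincar\'e biextension $\cP$ extends to this model, and $\langle P,P'\rangle=\deg(P,P')^*\cP$ \cite[Chapter III]{MB}. A rational section $t$ of this line bundle lifts $P$ to the extension of $B$ by $\mathbb G_m$ defined by $P'$. The Kummer class of the lift is a class $c$ as in Lemma \ref{lem:res}, on a smaller open set. Its residue vanishes where $t$ generates the line bundle, so $r_z=\pm\ord_zt$. This proves the formula up to a sign that depends only on conventions.

One example determines the sign. Take $B$ to be a constant elliptic curve and $P$ a nonconstant point. Let $t$ trivialize $(P,P)^*\cP^{-1}$ on $E^\circ$. In the construction of polarized degenerations \cite[Chapter III]{FC}, the period is a section of $(P,P)^*\cP^{-1}$ that vanishes on the special fibre. So the period $\pi t$ defines a degenerating principally polarized abelian surface over $\mathcal O(E^\circ)[[\pi]]$.

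For its sheaf $H$, a generator $y$ of $\gr_1H$ satisfies $\psi(y,Ny)=1$, and the local monodromy at $z$ is $N'=(\ord_zt)N$. Apply Lemma \ref{lem:res} to $\cL=M_0H$, with $M_{-1}H$ identified with $\CC$ by $\psi(y,\cdot)$, and to the class $c$ of the extension $H$. Because $\Gamma$ preserves $\psi$, the bilinear form that occurs is $\psi$; see \eqref{eq:X} below. We get
\[
\{\kappa(P),\kappa(P)\}_\psi=\sum_z\ord_zt=-\langle P,P\rangle .\qedhere
\]
\end{proof}

We need a version with values in endomorphisms. Fix a special point of $E$, and use its inner product on $V_\ell B$.

\begin{lemma}\label{lem:theta}
Let $P\in B^r(F)\otimes\R$. There is an element $\Theta\in\End(B^r)\otimes\R$, positive semidefinite as an operator on $V_\ell B^r$, such that $P\in\Theta(B^r(F)\otimes\R)$ and
\[
\{u\kappa(P),\kappa(P)\}_\psi=-\tr(u\Theta)\qquad\text{for all }u\in\End_\Gamma(V_\ell B^r).
\]
\end{lemma}

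\begin{proof}
Define $\Theta$ by $\tr(u\Theta)=\langle uP,P\rangle$ for $u\in\End(B^r)\otimes\R$. Then $\Theta^\dagger=\Theta$, and $\tr(u^\dagger u\Theta)=\langle uP,uP\rangle\ge0$. Endomorphisms commute with $J$ by the proof of Proposition \ref{prop:flat}, so $\dagger$ is the Hermitian adjoint. Taking $u$ to be a spectral projector of $\Theta$ shows that $\Theta$ is positive semidefinite. It also shows that the projector onto $\ker\Theta$ kills $P$, so $P$ lies in the image of $\Theta$.

By Lemma \ref{lem:NT}, the displayed formula holds for $u\in\End(B^r)\otimes\CC$. Both sides are unchanged when $u$ is conjugated by a sufficiently divisible power of Frobenius. By the theorem of Tate, Zarhin and Mori, this power acts semisimply on $\End_\Gamma(V_\ell B^r)$ with invariants $\End(B^r)\otimes\CC$. So the formula holds for all $u$.
\end{proof}

\subsection{The sum of the slopes}

Let $\xi\in H^1(U_{K^{\rm nr}},V)$ have weight $w+2$. At each special point $z\in E$, it gives a local class and hence a function $g_{E,z}$. Along $E^\circ$, it gives a class $\xi_E$ in the hypercohomology of
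\[
\cK=[V\xrightarrow{N}V(-1)] .
\]
Such a class is represented by a cocycle $c$ on $\Gamma$ and a vector $n$ with $(\gamma-1)n=Nc(\gamma)$.

Let $M_0'\subset M_0V$ be the preimage of $\ker(N:\gr_0V\to\gr_{-2}V)$. For $a=0,1$, consider the subcomplex $\cK_a=[M_aV\to M_0'(-1)]$ of $\cK$.

\begin{lemma}\label{lem:lift}
The class $\xi_E$ lifts to a class of weight $w+2$ in $H^1(E^\circ,\cK_1)$.
\end{lemma}

\begin{proof}
We show that weight $w+2$ does not occur in $H^1(E^\circ,\cK/\cK_1)$. The group $H^1(E^\circ,V/M_1)$ has weights at least $w+3$ by \cite[3.3.5]{D3}. The part of $H^0(E^\circ,V/M_0')(-1)$ of weight $w+2$ is $H^0(E^\circ,M_0/M_0')(-1)$. This lies in the image of $H^0(E^\circ,V/M_1)$, because $N$ maps $\gr_2V$ isomorphically onto $M_0/M_0'$.
\end{proof}

Represent a lift by $(c,n)$, and let $x_E$ be the image of $n$ in $\gr_0V$. It is $\Gamma$-invariant and killed by $N$. It is determined by the residue of $\xi$ in $H^0(E^\circ,V/NV)(-1)$. In particular, if $\xi$ has coefficients in a direct summand of $V$, then $x_E$ lies in the graded sheaf of that summand.

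At each special point, the lift gives a representative of the local class to which Lemma \ref{lem:slope} applies, with $x=x_E$. So the right derivative $g'_{E,z}(0)$ exists.

\begin{proposition}\label{prop:vertex}
If $x_E$ is Lefschetz, then $\sum_zg'_{E,z}(0)\ge0$. If equality holds, then $\xi_E$ lifts to a class of weight $w+2$ in $H^1(E^\circ,\cK_0)$.
\end{proposition}

\begin{proof}
Write $x=x_E$, and let $\bar x$ be the linear form of Proposition \ref{prop:flat}. Let $\cL$ be the pushout of $M_1V$ along $\bar x:M_0V\to\CC$. It is an extension of $\gr_1V$ by $\CC$. Let $\alpha\in H^1(E^\circ,\gr_1V)$ be the image of $c$.

We check the hypotheses of Lemma \ref{lem:res} at a special point $z$. The linear form $(\,\cdot\,,x)$ on $M_1V_z$ extends $\bar x$. It kills $N'M_1V_z$, since $N'^*x=\sum_{i\in I}\beta_iR_ix$ has $Y_I=2$. So $\cL$ splits near $z$. By Lemma \ref{lem:slope}, the class $c$ is represented near $z$ by a vector $n'\in M_0$. So $\alpha$ vanishes near $z$, and $r_z=(n',x)$. The same lemma gives $g'_{E,z}(0)=2\re r_z$.

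We now compute $\sum r_z$, using the bases and the inner product at one special point. Let $r=|I|$. For $b=(b_i)_{i\in I}\in V_\ell B^r$, let $X(b)$ be the element of degree $-1$ in $\mathfrak{sp}(\gr H)$ with $X(b)y_i=b_i$. Put $X^+(b)=[R_I,X(b)]$. For $v\in\gr_0H$ and $i\in I$, we have
\begin{equation}\label{eq:X}
X(b)v=\sum_{i\in I}\psi(v,b_i)t_i,\qquad X^+(b)v=\sum_{i\in I}\psi(v,b_i)y_i,\qquad X^+(b)t_i=-b_i .
\end{equation}
From these formulas,
\[
[N,X^+(b)]=X(b),\qquad X(b)^*=X^+(Jb).
\]
Both identities persist on $\gr V$.

By Section \ref{ss:comp}, the class of $H/M_{-1}$ is $\kappa=\kappa(P)$ for some $P\in B^r(F)\otimes\R$. Since $\Gamma$ preserves $\psi$, an element $\gamma$ acts on $V$ by its graded action followed by $1+X(\kappa(\gamma))$, modulo terms of degree at most $-2$.

Define a $\Gamma$-equivariant map $\phi:V_\ell B^r\to\gr_1V$ by $\phi(b)=X^+(b)x$. Reducing $(\gamma-1)n=Nc(\gamma)$ modulo $M_{-2}$ gives $N\alpha=X(\kappa)x=N\phi(\kappa)$. As $N:\gr_1V\to\gr_{-1}V$ is an isomorphism, $\alpha=\phi(\kappa)$. Similarly, the extension $\cL$ is obtained from $\kappa$ through the pairing $(v,b')\mapsto\bar x(X(b')v)$.

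Lemma \ref{lem:res} now gives $\sum r_z=\{\kappa,\kappa\}_{\mathsf b}$, where
\[
\mathsf b(b,b')=\bar x\bigl(X(b')\phi(b)\bigr)=\bigl(\phi(b),\phi(Jb')\bigr)=-\psi(\phi^*\phi\,b,b').
\]
The first expression is $\Gamma$-invariant, so $\phi^*\phi$ commutes with $\Gamma$. By Lemma \ref{lem:theta},
\[
\sum_zr_z=\tr(\phi\,\Theta\,\phi^*)\ge0 .
\]
If this trace is zero, then $\phi\Theta=0$. As $P$ lies in the image of $\Theta$, we get $\alpha=0$. Since $\cK_1/\cK_0=\gr_1V$, the class lifts to $\cK_0$.
\end{proof}

\section{Weight-monodromy for families over curves}\label{s:proof}

We first reduce purity to the absence of a single weight. We then exclude that weight with the results of the last two sections, and derive the corollaries.

\subsection{Background on purity}

Direct summands, duals and tensor products of pure representations are pure. So is an extension of two pure representations of the same weight.

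As a graded vector space with a nilpotent operator, any $\mathsf M$ is a sum of Jordan blocks. The \emph{centre} of a block is the average of its weights, and $\mathsf M$ is pure of weight $n$ exactly when all centres equal $n$. Let $S_m$ be the $(m-1)$st symmetric power of the Tate module of a Tate curve over $K$. It is one block of length $m$ and centre $1-m$. The following lemma is a variant of Deligne's use of tensor products in \cite[1.8.4]{D3}.

\begin{lemma}\label{lem:one}
Suppose that $\mathsf M$ has integer weights, and that for every $m\ge1$ the weight $n+2-m$ does not occur in the kernel of $N$ on $\mathsf M\otimes S_m$. Then every block of $\mathsf M$ has centre at most $n$.
\end{lemma}

\begin{proof}
Suppose a block has length $a$ and centre $n+d$, with $d\ge1$. Take $m=a+d-1$. By the Clebsch--Gordan rule, $\mathsf M\otimes S_m$ has a block of length $d$ and centre $n+d+1-m$. Its lowest weight is $n+2-m$.
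\end{proof}

\subsection{Proof of the main theorems}

\begin{proposition}\label{prop:key}
Let $V=H^{\otimes k}$, and let $\xi\in H^1(C_{K^{\rm nr}},j_*V)$ have weight $w+2$. If $x_E$ is Lefschetz for every component $E$, then $\xi$ vanishes on $C_{\overline K}$.
\end{proposition}

\begin{proof}
Regard $\xi$ as a class on $U_{K^{\rm nr}}$, and consider
\[
\Sigma=\sum_E\sum_{z\in E}g'_{E,z}(0).
\]
By Proposition \ref{prop:vertex}, each inner sum is nonnegative. Now group the terms by special point instead. A node contributes $g'(0)-g'(1)$, which is at most zero by convexity. At a cusp we have $n'\in N'V_z$, because $\xi$ comes from $j_*V$. So a cusp contributes at most zero by Lemma \ref{lem:cusp}.

It follows that $\Sigma=0$ and that all these inequalities are equalities. Each function $g$ is then affine. By Proposition \ref{prop:convex}, the local class at each special point $z$ is constant, say $(\sigma_z,0)$. By Proposition \ref{prop:vertex}, each $\xi_E$ lifts to a class $(c,n)$ of weight $w+2$ in $\cK_0$.

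By Lemma \ref{lem:rigid}, the class $c\in H^1(E^\circ,M_0V)$ vanishes near each special point. So it comes from $H^1_c(E^\circ,M_0V)$, which has weights at most $w+1$ \cite[3.3.4]{D3}. Hence $c=0$. The lift therefore comes from a section $\sigma_E\in H^0(E^\circ,M_0')$ of weight $w$. The second part of Lemma \ref{lem:rigid} shows that $\sigma_E=\sigma_z$ at every special point of $E$. In particular $N\sigma_E=0$.

Let $\tilde\jmath$ be the inclusion of $U_{K^{\rm nr}}$ in the base change of $\cC$ to the integers of $K^{\rm nr}$. The sections $\sigma_E$ and $\sigma_z$ glue to a section of $\tilde\jmath_*V$ over $\cC_0$. By proper base change, this is an element $\sigma\in H^0(U_{K^{\rm nr}},V)$ of weight $w$. Proper base change also gives an exact sequence
\[
0\to H^1(\cC_0,\tilde\jmath_*V)\to H^1(U_{K^{\rm nr}},V)\to H^0(\cC_0,R^1\tilde\jmath_*V).
\]
The class $\xi-\sigma\cup[\pi]$ has weight $w+2$ and maps to zero on the right. The stalk of $\tilde\jmath_*V$ at any closed point lies in $\ker N(s)$, so it has weights at most $w$. The group on the left thus has weights at most $w+1$. Hence $\xi=\sigma\cup[\pi]$, and this class vanishes over $\overline K$.
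\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
The geometric monodromy of $V$ is semisimple. So $H^0(C_{\overline K},j_*V)$ is a direct summand of a stalk of $V$, which is pure by Grothendieck's theorem for abelian varieties. The case $i=2$ follows by duality.

Let $\mathsf M=H^1(C_{\overline K},j_*V)$. Inertia acts unipotently on the stalks of the nearby cycles of $j_*V$ on a good model, hence on $\mathsf M$. So $\ker N$ is the space of inertia invariants. Inertia has $\ell$-cohomological dimension one, so $H^1(C_{K^{\rm nr}},j_*V)$ maps onto $\ker N$. A class of weight $w+2$ in $\ker N$ therefore lifts to a class $\xi$ of the same weight. Each $x_E$ is an invariant of $\gr V$, hence Lefschetz. By Proposition \ref{prop:key}, weight $w+2$ does not occur in $\ker N$.

Now multiply $\cA$ by a constant Tate curve with rational $\ell^2$-torsion. The model remains good. The sheaf $V\otimes S_m$ is a direct summand of a tensor power of the new Tate module. It satisfies the same hypothesis, since $\gr S_m$ is built from invariant vectors. So weight $w+3-m$ does not occur in the kernel of $N$ on $\mathsf M\otimes S_m$.

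By Lemma \ref{lem:one}, all blocks of $\mathsf M$ have centre at most $w+1$. The same argument for $V^\vee$, together with Poincar\'e duality, shows that they have centre at least $w+1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Pass to a good model by Lemma \ref{lem:good}, and combine Proposition \ref{prop:small} with Theorem \ref{thm:general}.
\end{proof}

\subsection{Applications}

\begin{proof}[Proof of Corollary \ref{cor:var}]
All cohomology in this proof is geometric, and we extend $K$ freely. Let $U$ be the locus over which $f$ is smooth, and put $\mathcal R^a=R^af_*\overline\Q_\ell|_U$. On a finite cover of a dense open subset, the K\"unneth formula writes $\mathcal R^a$ as a sum of Tate twists of direct summands of $H^{\otimes k}$, for a small abelian scheme. So $H^i(C,j_*\mathcal R^a)$ is pure of weight $i+a$.

By the decomposition theorem \cite{BBD}, the image of $H^n(X)\to H^n(f^{-1}U)$ is an extension of $H^0(C,j_*\mathcal R^n)$ by $H^1(C,j_*\mathcal R^{n-1})$. So this image is pure of weight $n$.

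The kernel is the image of the Gysin map from $\bigoplus H^{n-2}(\widetilde X_i)(-1)$, where the $\widetilde X_i$ resolve the components of the singular fibres \cite[8.2.8]{D2}. By the semisimplicity of Andr\'e's motives in characteristic zero \cite{An}, this image is a direct summand of the source. In case (2) the source is pure.

In case (1), hard Lefschetz lets us assume $n\le4$. The cohomology of a smooth projective variety in degrees at most two is a direct summand of the cohomology of a variety of dimension at most two. So the source is pure by \cite{RZ,dJ}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:scholl}]
Pass to a normal subgroup of finite index that is contained in $\Gamma(3)$, and enlarge the number field. The corresponding curve $C$ carries a family of elliptic curves over an open subset. Scholl's representation is a direct summand of $H^1(C_{\overline\Q},j_*\Sym^rH)(-r)$. Apply Theorem \ref{thm:main} over each completion.
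\end{proof}

\begin{remark}\label{rem:end}
The varieties treated here differ from the ample complete intersections of \cite{PS,W}. In dimension at least three, a smooth ample complete intersection in a smooth projective toric variety is simply connected, and one in an abelian variety contains no rational curve. A Kuga--Sato variety over a curve of positive genus, with at least one singular fibre, has neither property.

The hypothesis of Theorem \ref{thm:general} enters only through Proposition \ref{prop:flat}. For general $\cA$, a component may carry invariant tensors that are not Lefschetz, such as Weil classes or the invariants of Mumford's families of fourfolds. The Tate and Hodge standard conjectures for abelian varieties over finite fields, whose recent proofs are reported in \cite{Mi2}, give positivity for such tensors at each closed point. We do not use these results. To treat all abelian schemes by our method, one would also need parallel transport along the component to respect that positivity, and we have not proved this.
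\end{remark}

\begin{thebibliography}{BBD}
\bibitem[An]{An} Y.~Andr\'e, \emph{Pour une th\'eorie inconditionnelle des motifs}, Publ. Math. IH\'ES 83 (1996).
\bibitem[Be]{Be} A.~Beilinson, \emph{Height pairing between algebraic cycles}, Lecture Notes in Math. 1289 (1987).
\bibitem[BBD]{BBD} A.~Beilinson, J.~Bernstein, P.~Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).
\bibitem[Car]{Car} H.~Carayol, \emph{Sur les repr\'esentations $\ell$-adiques associ\'ees aux formes modulaires de Hilbert}, Ann. Sci. ENS 19 (1986).
\bibitem[dJ]{dJ} A.~J.~de Jong, \emph{Smoothness, semi-stability and alterations}, Publ. Math. IH\'ES 83 (1996).
\bibitem[D1]{D1} P.~Deligne, \emph{Th\'eorie de Hodge I}, Actes ICM Nice (1970).
\bibitem[D2]{D2} P.~Deligne, \emph{Th\'eorie de Hodge III}, Publ. Math. IH\'ES 44 (1974).
\bibitem[D3]{D3} P.~Deligne, \emph{La conjecture de Weil II}, Publ. Math. IH\'ES 52 (1980).
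\bibitem[FC]{FC} G.~Faltings, C.-L.~Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.
\bibitem[I1]{I1} T.~Ito, \emph{Weight-monodromy conjecture for certain threefolds in mixed characteristic}, IMRN (2004).
\bibitem[I2]{I2} T.~Ito, \emph{Weight-monodromy conjecture over equal characteristic local fields}, Amer. J. Math. 127 (2005).
\bibitem[I3]{I3} T.~Ito, \emph{Weight-monodromy conjecture for $p$-adically uniformized varieties}, Invent. Math. 159 (2005).
\bibitem[Liu]{Liu} Q.~Liu, \emph{Stable reduction of finite covers of curves}, Compos. Math. 142 (2006).
\bibitem[LZ]{LZ} Q.~Lu, W.~Zheng, \emph{Slopes and weights of $\ell$-adic cohomology of rigid spaces}, arXiv:2502.05421.
\bibitem[Mi1]{Mi1} J.~S.~Milne, \emph{Lefschetz classes on abelian varieties}, Duke Math. J. 96 (1999).
\bibitem[Mi2]{Mi2} J.~S.~Milne, \emph{On the Hodge, Tate, and standard conjectures for abelian varieties}, arXiv:2612.32557.
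\bibitem[MB]{MB} L.~Moret-Bailly, \emph{Pinceaux de vari\'et\'es ab\'eliennes}, Ast\'erisque 129 (1985).
\bibitem[Nak]{Nak} Y.~Nakkajima, \emph{A wide class of new examples where the monodromy-weight conjecture holds}, arXiv:2612.24613.
\bibitem[RZ]{RZ} M.~Rapoport, T.~Zink, \emph{\"Uber die lokale Zetafunktion von Shimuravariet\"aten}, Invent. Math. 68 (1982).
\bibitem[MS]{MS} M.~Saito, \emph{Monodromy filtration and positivity}, arXiv:math/0006162.
\bibitem[TS1]{TS1} T.~Saito, \emph{Modular forms and $p$-adic Hodge theory}, Invent. Math. 129 (1997).
\bibitem[TS2]{TS2} T.~Saito, \emph{Hilbert modular forms and $p$-adic Hodge theory}, Compos. Math. 145 (2009).
\bibitem[Sch]{Sch} A.~J.~Scholl, \emph{Modular forms and de Rham cohomology; Atkin--Swinnerton-Dyer congruences}, Invent. Math. 79 (1985).
\bibitem[PS]{PS} P.~Scholze, \emph{Perfectoid spaces}, Publ. Math. IH\'ES 116 (2012).
\bibitem[W]{W} P.~Wear, \emph{Perfectoid covers of abelian varieties and the weight-monodromy conjecture}, arXiv:2303.05610.
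\end{thebibliography}

\end{document}
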